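\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={7.0in,9.5in},centering]{geometry}
\usepackage[comma,numbers,square,sort&compress]{natbib}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmo}{\mathrm{o}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\wn}[1]{\|#1\|_W}

\begin{document}

\title{Stability of Nozaki--Bekki holes\\ in the complex Ginzburg--Landau equation}
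\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Nozaki--Bekki holes of the complex Ginzburg--Landau equation $A_t=A+(1+\rmi b)A_{xx}-(1+\rmi c)|A|^2A$ are the standard example of sources. Evidence for their stability has come from computations and formal asymptotics. The existing nonlinear theory for sources takes spectral stability as a hypothesis, and it excludes the cubic equation, whose holes have a third neutral mode. We prove that the standing hole is spectrally stable when $b$ is large and $\frac34<c/b^2<\frac32$, and that both constants are sharp. We then prove that the family of holes is nonlinearly stable: every solution that starts near the standing hole converges, exponentially and in an expanding cone, to a hole that in general travels. Perturbations need not be localized. We also verify the spectral hypothesis of Beck, Nguyen, Sandstede and Zumbrun for an open set of cubic-quintic equations.
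\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

We study the hole solutions of the complex Ginzburg--Landau equation
\begin{equation}\label{e:cgl}
A_t=A+(1+\rmi b)A_{xx}-(1+\rmi c)|A|^2A,\qquad b\neq c,
\end{equation}
where $x\in\R$ and $A(x,t)\in\C$. Nozaki and Bekki \cite{NB84,BN85} found an explicit one-parameter family of solutions in which a dip of $|A|$ moves at constant speed and emits a plane wave to either side. The group velocities of these waves point away from the dip, so the holes are sources in the sense of \cite{SS04}. Our aim is to prove that they are stable for an open set of parameters $(b,c)$.

Sources matter because they impose their wave number on the surrounding medium. Beck, Nguyen, Sandstede and Zumbrun began their nonlinear stability theory with a Burgers-type model \cite{BNSZ12}, which isolates the main difficulty: a localized perturbation shifts the core, and the shift is then carried to infinity. They went on to show that spectral stability implies nonlinear stability under strongly localized perturbations, first for the cubic-quintic Ginzburg--Landau equation \cite{BNSZ14} and then for reaction-diffusion systems \cite{BNSZ18}. These theorems leave the basic example open, for two reasons. First, spectral stability is assumed, and its verification in some asymptotic regime is posed as an open problem in \cite[\S1.2]{BNSZ14}. Second, the eigenvalue at the origin is required to be double. For \eqref{e:cgl} it is at least triple, because the holes come in a family, so the theory does not apply to \eqref{e:cgl} for any $(b,c)$.

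Numerical and semi-analytical studies \cite{CM92,PSAK95} locate a narrow band of parameters in which the holes appear to be stable; see \cite{Lega01,AK02} for reviews. The work closest to ours is that of Stiller, Popp and Kramer \cite{SPK95}, who applied matched asymptotics to the Schr\"odinger limit $b,c\to\infty$. They identified the scaling $c\sim b^2$, predicted the threshold $c=\frac34b^2$ for stability of the core, and computed the effect of a small quintic term. On the rigorous side, Doelman \cite{Doelman96} showed that a quintic term breaks up the family, and partial results on the spectrum of standing holes are due to Kapitula and Rubin \cite{KR00} and to Sandstede and Scheel \cite{SS05}. We know of no earlier proof that a Nozaki--Bekki hole is spectrally or nonlinearly stable.

To state our results, we normalize the equation. Let
\[
\gamma=1+\rmi b,\qquad \beta=(1-\rmi\alpha)(2-\rmi\alpha),\qquad\text{where}\quad (b-c)(2-\alpha^2)=3\alpha(1+bc).
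\]
The last equation says that $\gamma\beta=\beta_*(1+\rmi c)$ with $\beta_*$ real. Passing from one root $\alpha$ to the other root $-2/\alpha$ multiplies $\beta$ by $-2/\alpha^2$, and we choose the root for which $\beta_*>0$. After rescaling $x$, $t$, $A$ and passing to a rotating frame, \eqref{e:cgl} becomes
\begin{equation}\label{e:main}
A_t=\gamma\left(A_{xx}+(\beta+\alpha^2)A-\beta|A|^2A\right).
\end{equation}
For small $s\in\R$, the holes are the solutions $\rme^{-\rmi\Omega_st}H_s(x-V_st)$ with
\begin{equation}\label{e:holes}
H_s(x)=\kappa_s\big(\tanh(\kappa_sx)+(\alpha+2\rmi)s\big)\cosh(\kappa_sx)^{\rmi\alpha}\rme^{-\rmi\beta_*\kappa_ssx},\qquad V_s=-6\alpha|\gamma|^2\kappa_ss,
\end{equation}
where $\kappa_s>0$ and $\Omega_s\in\R$ are determined by
\[
\kappa_s^2\gamma\left(\beta+\alpha^2+s^2\big[\beta(4+\alpha^2+2\beta_*)-\beta_*^2\big]\right)=\gamma(\beta+\alpha^2)+\rmi\Omega_s.
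\]
This can be checked by substitution, using $\rmi\beta=(1-\rmi\alpha)(\alpha+2\rmi)$ and $\gamma(\beta-\beta_*)=-3\rmi\alpha|\gamma|^2$. Throughout, we write $T=\tanh x$ and $S=\sech^2x$. The standing hole $H_0=T\cosh^{\rmi\alpha}x$ is an equilibrium of \eqref{e:main}. Setting $A=(T+w)\cosh^{\rmi\alpha}x$ and linearizing gives $w_t=\cL w$, where
\[
\cL=\gamma L,\qquad Lw=w''+2\rmi\alpha Tw'+2(1-\rmi\alpha)Sw-2\beta T^2\Re w.
\]
We regard $\cL$ as an operator on pairs $(\Re w,\Im w)$ and denote its constant-coefficient limit at $x=+\infty$ by $\cL_\infty$. Rotation, translation and the parameter $s$ give the three functions
\begin{equation}\label{e:modes}
e_1=\rmi T,\qquad e_2=S+\rmi\alpha T^2,\qquad e_3=\alpha+2\rmi-\rmi\beta_*xT,
\end{equation}
which satisfy $\cL e_1=\cL e_2=0$ and $\cL e_3=6\alpha|\gamma|^2e_2$. They belong to $X_\eta:=\{w:\rme^{-\eta|x|}w\in L^2(\R)\}$ for each $\eta>0$. We call the hole \emph{spectrally stable with multiplicity $n$} if the following two conditions hold.
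\begin{itemize}
\item[(S1)] The eigenvalues of $\cL_\infty$ on the Fourier modes $\rme^{\rmi\xi x}$ have negative real part, except for a simple eigenvalue $0$ at $\xi=0$, which continues as $-\rmi c_\mathrm{g}\xi-D_0\xi^2+\rmO(\xi^3)$ with $c_\mathrm{g}>0$ and $D_0>0$.
\item[(S2)] For each sufficiently small $\eta>0$, the spectrum of $\cL$ on $X_\eta$ meets the closed right half-plane only at the origin, which is an isolated eigenvalue of algebraic multiplicity $n$.
\end{itemize}

\begin{Theorem}\label{t:spec}
Let $\mathcal{K}\subset(0,\infty)$ be a compact interval that contains neither $\frac34$ nor $\frac32$. There is a $b_0$ such that the following is true for all $b\geq b_0$ and $c/b^2\in\mathcal{K}$.
\begin{itemize}
\item[(i)] If $\mathcal{K}\subset(\frac34,\frac32)$, then the standing hole is spectrally stable with multiplicity three.
\item[(ii)] If $\mathcal{K}\subset(0,\frac34)$, then $\cL$ has a positive eigenvalue with an exponentially localized eigenfunction.
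\item[(iii)] If $\mathcal{K}\subset(\frac32,\infty)$, then $D_0<0$, so that the emitted plane waves are spectrally unstable.
\end{itemize}
\end{Theorem}

The third neutral mode changes the nonlinear problem. A perturbation can alter the speed of the hole, and with it the emitted wave numbers. The phase difference between the solution and the original hole then grows without bound, in contrast to the plateau of fixed height found in \cite{BNSZ12,BNSZ14,BNSZ18}. We therefore measure distances by
\[
\dist_j(A,B):=\|A-B\|_{C^j[-1,1]}+\sup_{y\in\R}\inf_{\vartheta\in\R}\|A-\rme^{\rmi\vartheta}B\|_{C^j[y-1,y+1]}.
\]
Note that $\dist_j(H_s,H_0)=\rmO(|s|)$ and that $\dist_0(\rme^{\rmi\phi}(H_0+v),H_0)\leq C(|\phi(0)|+\|\phi'\|_{L^\infty}+\|v\|_{L^\infty})$. Our main result thus covers all small bounded perturbations, all small changes of wave number, and all slowly travelling holes.

\begin{Theorem}\label{t:main}
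Let $(b,c)$ be as in Theorem~\ref{t:spec}(i) or, more generally, any pair with $b\neq c$ for which the standing hole is spectrally stable with multiplicity three. There are constants $\epsilon_0,\eta,\eta_0,C_0>0$ with the following property. If $A_0$ is continuous and $\epsilon:=\dist_0(A_0,H_0)\leq\epsilon_0$, then the solution of \eqref{e:main} with $A(\cdot,0)=A_0$ is global, and there are $s_\infty,y_\infty,\vartheta_\infty\in[-C_0\epsilon,C_0\epsilon]$ such that
\[
\hat A(x,t):=\rme^{\rmi(\Omega_{s_\infty}t-\vartheta_\infty)}A(x+y_\infty+V_{s_\infty}t,t)
\]
satisfies
\[
\dist_0(\hat A(\cdot,t),H_{s_\infty})\leq C_0\epsilon,\qquad
|\hat A(x,t)-H_{s_\infty}(x)|\leq C_0\epsilon\,\rme^{\eta|x|-\eta_0t}
\]
for all $x\in\R$ and $t\geq0$. Moreover, there is a nonzero real-linear functional $\ell$ on $C_c^\infty(\R)$ such that, for $A_0=H_0+\sigma v$ with $v\in C_c^\infty(\R)$, we have $s_\infty=\sigma\ell(v)+\rmO(\sigma^2)$ as $\sigma\to0$.
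\end{Theorem}

The last assertion shows that a typical compactly supported perturbation sets the hole in permanent motion, so that only the family can be asymptotically stable. Our third result concerns the cubic-quintic equation
\begin{equation}\label{e:quintic}
A_t=\gamma\left(A_{xx}+(\beta_\mu+\alpha^2)A-\beta_\mu|A|^2A+\rmi\mu(1-|A|^2)^2A\right),\qquad\mu=\mu_1+\rmi\mu_2.
\end{equation}

\begin{Theorem}\label{t:quintic}
Let $(b,c)$ be as in Theorem~\ref{t:spec}(i). For small $\mu\in\C$, there are a coefficient $\beta_\mu$ and an odd stationary source $H^\mu$ of \eqref{e:quintic} that depend analytically on $(\mu_1,\mu_2)$ and reduce to $\beta$ and $H_0$ at $\mu=0$. For small $\mu\neq0$, this source is spectrally stable with multiplicity two if $|\mu_2|\leq\mu_1$, and its linearization has a positive eigenvalue if $|\mu_2|\leq-\mu_1$.
\end{Theorem}

Up to scaling, $(b,\alpha,\mu)$ are local coordinates on the space of cubic-quintic equations. Theorem~\ref{t:quintic} therefore establishes the spectral stability assumed in \cite{BNSZ14} on an open set of parameters. We do not determine the stability region for moderate $b$ or for fast holes, and we do not resolve the shape of the outgoing wave-number fronts in Theorem~\ref{t:main}.

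For $b=\infty$, the hole is the dark soliton of the defocusing Schr\"odinger equation, whose linearization can be solved explicitly. We use this to confine unstable eigenvalues to a neighbourhood of the origin. There we expand the Evans function with the spatial exponent as an independent variable, in the spirit of the far-field/core decompositions of \cite{PS10}. The nonlinear proof combines exponential decay in $X_\eta$ with a uniform bound in an unweighted norm, a strategy familiar from \cite{PW94}. The uniform bound is the delicate step. Results on nonlocalized perturbations of wave trains such as \cite{dR22,AdR25} require a bounded phase, which we do not have. We instead test the equation against a solution of an adjoint Fokker--Planck equation, as in Evans' method for Hamilton--Jacobi equations \cite{Evans10}, and control the errors by the dissipation of Fisher information \cite{McKean66}.

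Theorems~\ref{t:spec} and~\ref{t:quintic} are proved in \S\ref{s:spec}, and Theorem~\ref{t:main} in \S\ref{s:nl}. Auxiliary notation is local to each section.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of the spectral theorems}\label{s:spec}

We treat both theorems at once, the cubic case being $\mu=0$. Set $h=-\alpha$ and $a=1/b$.

\subsection{Derivation of the eigenvalue problem}

On the half line $x\geq0$, let $\cY_0^j=\{f:\rme^xf\in C_\mathrm{b}^j\}$ and $\cY^j=\C\oplus\cY_0^j$, and define
\[
L_1=\partial_x^2-4+6S,\qquad L_2=\partial_x^2+2S.
\]
The equation $L_1p=0$ is solved by $S$ and by an odd function that grows like $\rme^{2x}$, while $L_2q=0$ is solved by $T$ and $xT-1$. Variation of constants and integration by parts give the following facts.
\begin{itemize}
\item[(F1)] The map $p\mapsto(L_1p,p(0))$ is an isomorphism $\cY^2\to\cY^0\times\C$ and $\cY^2_0\to\cY^0_0\times\C$. If $p,p',p''$ are polynomially bounded, then $p'(0)=-\int_0^\infty S\,L_1p\rmd x$.
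\item[(F2)] The map $L_2:\cY_0^2\to\cY_0^0$ is an isomorphism, and $q(0)=\int_0^\infty T\,L_2q\rmd x$ for $q\in\cY_0^2$.
\end{itemize}
We assign order one to $h$ and order two to $\mu_1,\mu_2$ and to the variables $\delta,\lambda,\nu$ introduced below. The symbol $\rmO_j$ stands for a convergent power series whose terms all have order at least $j$.

We seek $\beta_\mu=2-h^2+\rmi\beta_\mathrm{i}$, with $\beta_\mathrm{i}$ real, and $H^\mu=u\cosh^{-\rmi h}x$. The profile equation is
\[
u''-2\rmi hTu'+(h^2-\rmi h)Su+\beta_\mu(1-|u|^2)u+\rmi\mu(1-|u|^2)^2u=0,\qquad u-T\in\cY_0^2,\quad u(0)=0.
\]
For $\mu=0$ it is solved by $(u,\beta_\mathrm{i})=(T,3h)$. At $h=\mu=0$, its derivative with respect to $(\Re u,\Im u,\beta_\mathrm{i})$ is $(p,q,\beta')\mapsto(L_1p,L_2q+\beta'ST)$. This map is invertible by (F1) and (F2), because $\int_0^\infty ST^2\rmd x\neq0$. We obtain a solution that is analytic in $(h,\mu_1,\mu_2)$ near zero, and we extend $u$ to $\R$ as an odd function. Since $L_2(TS)=TS(4-10S)$, we have
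\begin{equation}\label{e:profile}
\Re u=T+\rmO_2,\qquad\Im u=\tfrac1{10}\mu_1TS+\rmO_3,\qquad\beta_\mathrm{i}=3h-\tfrac25\mu_1+\rmO_3.
\end{equation}
The linearization about $H^\mu$ is $\cL=\gamma L$ with
\[
Lw=w''-2\rmi hTw'+\big[(h^2-\rmi h)S+\beta_\mu(1-|u|^2)+\rmi\mu(1-|u|^2)^2\big]w-2\big[\beta_\mu+2\rmi\mu(1-|u|^2)\big]u\Re(\bar uw).
\]
Its kernel contains the odd function $\rmi u$ and the even function $u'-\rmi hTu$. In the components $(p,q)=(\Re w,\Im w)$, which we complexify from now on, \eqref{e:profile} gives
\begin{equation}\label{e:L}
L=\begin{pmatrix}L_1+2h^2T^2&2h(T\partial_x-S)-\frac35\mu_1S^2\\-2h(T\partial_x-S)-6hT^2&L_2\end{pmatrix}
+\begin{pmatrix}\rmO_2&\rmO_3\\\rmO_2&\rmO_2\end{pmatrix},
\end{equation}
where the second matrix is a multiplication operator. Now $\gamma^{-1}$ is a positive multiple of $a-\rmi$. After rescaling $\lambda$ by this positive factor, the eigenvalue problem reads
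\begin{equation}\label{e:evp}
Lw=\lambda\Gamma w,\qquad\Gamma=a+J,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
We replace the parameter $a$ by $\delta:=\frac12((2-h^2)a-\beta_\mathrm{i})$, so that
\begin{equation}\label{e:a}
a=\tfrac32h+\delta-\tfrac15\mu_1+\rmO_3,
\end{equation}
and we write $\delta=dh^2$ and $\mu=Mh^2$. For $\mu=0$, $c/b^2\in\mathcal{K}$ and $b\to\infty$, the equation for $\alpha$ gives $h=\frac{2}{3b}(1+\rmO(b^{-1}))$. Furthermore, $2\delta=a\Re(\gamma\beta)=a\Im(\gamma\beta)/c$, so that
\begin{equation}\label{e:d}
d=\frac{9b^2}{4c}\big(1+\rmO(b^{-1})\big).
\end{equation}
The three cases of Theorem~\ref{t:spec} therefore correspond to $\frac32<d<3$, $d>3$ and $d<\frac32$. Below, $h>0$ is small, $|M|\leq1$, and $d$ ranges over a compact subset of one of these intervals. All estimates are uniform in $d$ and $M$.

\subsection{Estimates for the essential spectrum}

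At $x=\infty$, equation \eqref{e:evp} has a solution proportional to $\rme^{\nu x}$ if and only if the matrix
\begin{equation}\label{e:matrix}
\begin{pmatrix}\nu^2-2(2-h^2)-a\lambda&2h\nu-\lambda\\\lambda-2h\nu-2\beta_\mathrm{i}&\nu^2-a\lambda\end{pmatrix}
\end{equation}
is singular. Its determinant is
\begin{equation}\label{e:disp}
\Delta(\lambda,\nu)=(1+a^2)\lambda^2+(4\delta-2a\nu^2-4h\nu)\lambda+\nu^4-(4-6h^2)\nu^2+4h\beta_\mathrm{i}\nu.
\end{equation}
For $\nu=0$, the roots are $\lambda=0$ and $\lambda=-4\delta/(1+a^2)$. Expanding the first of these, we find, in the rescaled units,
\[
c_\mathrm{g}=h\beta_\mathrm{i}/\delta>0,\qquad4\delta D_0=4-9/d^2+\rmO(h).
\]
This proves Theorem~\ref{t:spec}(iii), and we assume $d>\frac32$ from now on.

Both roots of $n_0\lambda^2+(n_1+\rmi n_2)\lambda+n_3+\rmi n_4$, with $n_0>0$, have negative real part if $n_1>0$ and $n_1^2n_3+n_1n_2n_4-n_0n_4^2>0$. For $\nu=\rmi\xi\neq0$, we have $n_1=4\delta+2a\xi^2\geq4dh^2$, and the second expression divided by $n_1^2\xi^2$ equals
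\[
\xi^2+4-6h^2-\frac{16h^2\beta_\mathrm{i}}{n_1}-\frac{16(1+a^2)h^2\beta_\mathrm{i}^2}{n_1^2}\geq4-\frac9{d^2}-Ch>0.
\]
Thus (S1) holds.

It follows that $\Delta(\lambda,\cdot)$ has no imaginary roots for $\Re\lambda\geq0$, $\lambda\neq0$. Since $\nu^2\sim(a\pm\rmi)\lambda$ for large $\lambda$, there are two roots on each side of the imaginary axis, and their real parts become large as $|\lambda|\to\infty$. At $\lambda=0$, the roots are $0$, $3h^2+\rmO(h^3)$ and $\pm2+\rmO(h)$. Hence, for all small $\eta>0$ (depending on $h$) and all $\Re\lambda\geq0$, two roots satisfy $\Re\nu\leq0$ and two satisfy $\Re\nu>\eta$.

We use the following standard consequences \cite[\S\S3--4]{Sandstede02}. In a neighbourhood of the closed right half-plane, $L-\lambda\Gamma$ is Fredholm of index zero on $X_\eta$, and the solutions of \eqref{e:evp} on $x\geq0$ with $\rme^{-\eta x}w\in L^2$ form a plane. We call these solutions admissible. They decay exponentially if $\Re\lambda\geq0$ and $\lambda\neq0$. The spectrum in this neighbourhood consists of the zeros of the Evans function, and the order of a zero is the algebraic multiplicity. Since \eqref{e:evp} is invariant under $x\mapsto-x$, the Evans function is, up to a nonzero factor,
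\begin{equation}\label{e:evans}
\det\big(w_1'(0),w_2'(0)\big)\cdot\det\big(w_1(0),w_2(0)\big)
\end{equation}
for any analytic basis $w_1,w_2$ of admissible solutions. The two factors detect even and odd eigenfunctions, respectively.

\subsection{Estimates for the point spectrum}

We need two lemmas, which are proved in \S\ref{s:lemmas}.

\begin{Lemma}\label{l:away}
For each $r>0$ there is an $h_0>0$ such that \eqref{e:evp} has no eigenvalues with $\Re\lambda\geq0$ and $|\lambda|\geq r$ when $0<h<h_0$.
\end{Lemma}

\begin{Lemma}\label{l:evans}
There are analytic functions $E_\mathrm{e},E_\mathrm{o}$ of $(h,\delta,\mu_1,\mu_2,\lambda,\nu)$ near zero, which are real for real arguments and vanish for $\lambda=\nu=0$, such that
\begin{equation}\label{e:E}
E_\mathrm{e}=\tfrac12\lambda^2-\tfrac23\delta\lambda+\tfrac4{15}\mu_1\lambda-2h^2\nu+\rmO_5,\qquad E_\mathrm{o}=-\nu+\rmO_3.
\end{equation}
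If $\nu$ is a small root of $\Delta(\lambda,\cdot)$ with $\Re\nu<\eta$, then $E_\mathrm{e}$ and $E_\mathrm{o}$ are, up to a nonzero constant, the two factors in \eqref{e:evans} for a basis that is analytic in $(\lambda,\nu)$.
\end{Lemma}

By Lemma~\ref{l:away}, we may assume that $\lambda$ is small. Then $\Delta(\lambda,\cdot)$ has two roots near $\pm2$ and two small roots. By \eqref{e:disp}, the small roots satisfy $|\nu|\leq C(h^2+|\lambda|)$ and
\begin{equation}\label{e:small}
4\nu^2-12h^2\nu=\lambda^2+4\delta\lambda+\rmo\big((h^2+|\lambda|)^2\big)\qquad\text{as }(h,\lambda)\to0.
\end{equation}
When $|\lambda|$ and $h^2/|\lambda|$ tend to zero, this gives $4\nu^2\sim\lambda^2$, and \eqref{e:E} gives $E_\mathrm{e}\sim\lambda^2/2$ and $E_\mathrm{o}\sim-\nu$. Hence there is an $R$, independent of $h$, such that all eigenvalues with $\Re\lambda\geq0$ satisfy $|\lambda|\leq Rh^2$.

Set $\lambda=h^2\Lambda$. By \eqref{e:small}, the small roots divided by $h^2$ converge to $\frac12(3\pm\sqrt{9+4d\Lambda+\Lambda^2})$. The radicand avoids $(-\infty,0]$ for $\Re\Lambda\geq0$, so the two roots are simple and analytic near the half disc $\{\Re\Lambda\geq0,\ |\Lambda|\leq R\}$. The root with the plus sign has real part larger than $\frac32$, so the admissible one converges to
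\[
N(\Lambda)=\tfrac12\Big(3-\sqrt{9+4d\Lambda+\Lambda^2}\Big).
\]
Evaluating \eqref{e:E} on this root, we obtain
\begin{equation}\label{e:limit}
h^{-2}E_\mathrm{o}\longrightarrow-N(\Lambda),\qquad
h^{-4}E_\mathrm{e}\longrightarrow e(\Lambda)+\tfrac4{15}\Lambda\Re M,\qquad
e(\Lambda):=\tfrac12\Lambda^2-\tfrac23d\Lambda-2N(\Lambda)
\end{equation}
as $h\to0$. The convergence is uniform, together with derivatives in $(\Lambda,M)$, on a complex neighbourhood of the half disc.

The only zero of $N$ with $\Re\Lambda\geq0$ is the simple zero $\Lambda=0$. Next, Taylor expansion gives
\begin{equation}\label{e:e0}
e(\Lambda)=\tfrac2{27}(9-d^2)\Lambda^2+\rmO(\Lambda^3).
\end{equation}
If $e(\Lambda)=0$, then $N=\Lambda(\Lambda/4-d/3)$. Substituting this into $4N^2-12N=\Lambda^2+4d\Lambda$ yields
\[
\Lambda^2\left[(\Lambda/4-d/3)^2-1\right]=0.
\]
The root $\Lambda=\frac43d+4$ would give $N=\Lambda$, which is impossible because $\Re N<\frac32$. The remaining nonzero root is $\Lambda=\frac43(d-3)$.

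Suppose that $M=0$ and $d<3$. The only zero of $eN$ in the closed right half-plane is then the triple zero at the origin. By Rouch\'e's theorem, for small $h$, the Evans function has three zeros in a small disc about $\Lambda=0$ and no others in the half disc. By \eqref{e:modes}, all three lie at the origin. This proves Theorem~\ref{t:spec}(i). If $M=0$ and $d>3$, then $e$ is negative for small $\Lambda>0$ and positive for large $\Lambda$. The real function $E_\mathrm{e}$ therefore changes sign on the positive axis, which proves Theorem~\ref{t:spec}(ii).

Finally, let $d<3$ and let $M$ be small. Again there are exactly three zeros to consider. Each of $E_\mathrm{o}$ and $E_\mathrm{e}$ vanishes at the origin, and the third zero $\Lambda_3$ is a simple real zero of $E_\mathrm{e}/\Lambda$ that vanishes for $M=0$. By \eqref{e:limit} and \eqref{e:e0},
\[
\Lambda_3=-\frac{18\Re M}{5(9-d^2)}+\rmo(|M|)\qquad\text{as }(h,M)\to0,
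\]
in agreement with the formal result of \cite{SPK95}. For fixed $(b,c)$, the number $d$ depends continuously on $\mu$, and Theorem~\ref{t:quintic} follows.

\subsection{Proofs of Lemmas~\ref{l:away} and~\ref{l:evans}}\label{s:lemmas}

\begin{proof}[\textbf{Proof of Lemma~\ref{l:away}}]
We first bound the eigenvalues. Let $w$ be an eigenfunction with $\Re\lambda\geq0$, $\lambda\neq0$ and $\|w\|_{L^2}=1$. By \eqref{e:L}, $L$ is the sum of $\partial_x^2+2hTJ\partial_x$, a bounded real diagonal matrix, and a multiplication operator of size $\rmO(h)$. The skew-symmetric part of $2hTJ\partial_x$ is $-hSJ$. Therefore
\[
\Re\langle Lw,w\rangle\leq-\tfrac12\|w'\|_{L^2}^2+C,\qquad|\Im\langle Lw,w\rangle|\leq Ch.
\]
We have $\langle\Gamma w,w\rangle=a+\rmi\sigma$ with $\sigma\in[-1,1]$. Multiplying $\lambda(a+\rmi\sigma)=\langle Lw,w\rangle$ by $a-\rmi\sigma$ gives
\[
0\leq(a^2+\sigma^2)\Re\lambda\leq a\left(C-\tfrac12\|w'\|_{L^2}^2\right)+Ch.
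\]
Since $h\leq Ca$, it follows that $\|w\|_{H^1}\leq C$. Pairing $\lambda w=\Gamma^{-1}Lw$ with $w$ now shows that $|\lambda|\leq C$, uniformly in $h$.

If the lemma fails, there are thus $h_n\to0$ and eigenvalues $\lambda_n\to\lambda\neq0$ with $\Re\lambda_n\geq0$, whose eigenfunctions $w_n$ are all even or all odd. The vectors $Y_n=(w_n,w_n')$, normalized by $|Y_n(0)|=1$, solve systems $Y_n'=(\mathcal{A}_n+\mathcal{B}_n(x))Y_n$ with $\mathcal{A}_n$ constant and $|\mathcal{B}_n(x)|\leq C\rme^{-x}$ for $x\geq0$. Along a subsequence, they converge locally uniformly to $Y=(w,w')\neq0$, where $w=(p,q)$ solves
\begin{equation}\label{e:nls}
L_1p=\lambda q,\qquad L_2q=-\lambda p,
\end{equation}
and the two stable eigenvalues of $\mathcal{A}_n$ converge to roots $\nu_1,\nu_2$ of $\nu^2(4-\nu^2)=\lambda^2$. If $\Re\lambda>0$, both have negative real part. If $\lambda$ is imaginary, one is negative and the other is one of two simple imaginary roots. In either case, the unstable eigenvalues converge to $-\nu_1,-\nu_2\notin\{\nu_1,\nu_2\}$. The unstable projections $\Pi_n$ therefore converge to a projection $\Pi$, and $\rme^{\mathcal{A}_nx}(1-\Pi_n)$ and $\rme^{-\mathcal{A}_nx}\Pi_n$ are bounded uniformly in $n$ and $x\geq0$. Since $Y_n$ decays, we have
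\begin{align*}
\Pi_nY_n(x)&=-\int_x^\infty\rme^{\mathcal{A}_n(x-y)}\Pi_n\mathcal{B}_nY_n\rmd y,\\
(1-\Pi_n)Y_n(x)&=\rme^{\mathcal{A}_n(x-x_0)}(1-\Pi_n)Y_n(x_0)+\int_{x_0}^x\rme^{\mathcal{A}_n(x-y)}(1-\Pi_n)\mathcal{B}_nY_n\rmd y.
\end{align*}
Fixing $x_0$ large, we deduce that $|Y_n|\leq C$ and $|\Pi_nY_n(x)|\leq C\rme^{-x}$ for $x\geq0$. The same bounds hold for $Y$ and $\Pi Y$.

The solutions of \eqref{e:nls} are the squared eigenfunctions of inverse scattering theory. Indeed, a direct calculation shows that
\[
w_\nu=(p_\nu,q_\nu)=\rme^{\nu x}\left(-\frac\nu\lambda\Big(S+\nu T-\frac{\nu^2}2\Big),\;T-\frac\nu2\right)
\]
satisfies $L_2q_\nu=-\lambda p_\nu$ and $\lambda L_1p_\nu=\nu^2(4-\nu^2)q_\nu$ for every $\nu$. Moreover, $\rme^{-\nu x}w_\nu$ has a nonzero limit as $x\to\infty$ if $\nu\neq2$, and
\[
w_\nu(0)=-\frac\nu{2\lambda}\big(2-\nu^2,\lambda\big),\qquad
w_\nu'(0)=-\frac12\Big(\frac{\nu^2(4-\nu^2)}\lambda,\nu^2-2\Big).
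\]
Suppose that $\nu_1\neq\nu_2$. The four functions $w_{\pm\nu_j}$ form a basis of solutions, and the bounds on $Y$ and $\Pi Y$ show that $w$ lies in the span of $w_{\nu_1}$ and $w_{\nu_2}$. As $\nu_1^2\neq\nu_2^2$, the vectors $w_{\nu_j}(0)$ are linearly independent, and so are the vectors $w_{\nu_j}'(0)$. But $w(0)=0$ or $w'(0)=0$, so $w=0$, a contradiction.

If $\nu_1=\nu_2$, then $\nu_1=-\sqrt2$, $\lambda=2$, and $w$ lies in the span of $w_\nu$ and $\partial_\nu w_\nu$ at $\nu=\nu_1$. Their values at $x=0$ are $(0,-\nu/2)$ and $(1,-1/2)$, and their derivatives are $(-1,0)$ and $(0,-\nu)$. We reach the same contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{l:evans}}]
We treat $\nu$ as a free parameter and look for $w=(p,q)=(P,Q)\cosh^\nu x$, with $P,Q\in\cY^2$, and a constant $\tau$ such that
\begin{equation}\label{e:border}
(L-\lambda\Gamma)w=(0,\tau\cosh^\nu x).
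\end{equation}
In terms of $(P,Q)$, the derivative $\partial_x$ becomes $\partial_x+\nu T$, so that the coefficients lie in $\cY^0$ and are analytic in all parameters. When the parameters vanish, the map
\[
(P,Q,\tau)\longmapsto\big(L_1P,\;L_2Q-\tau,\;P(0),\;Q'(0)\big)
\]
is an isomorphism by (F1), (F2) and $L_2T=0$. For small parameters, \eqref{e:border} therefore has unique solutions $w^\mathrm{e}$ and $w^\mathrm{o}$ with $(p(0),q'(0))=(\iota,0)$ and $(0,\iota)$, respectively, where $\iota=\Re u'(0)=1+\rmO_2$. The corresponding $(P,Q,\tau)$ are analytic in the parameters. We define
\[
E_\mathrm{e}=(p^\mathrm{e})'(0),\qquad E_\mathrm{o}=q^\mathrm{o}(0).
\]
For $\lambda=\nu=0$, the two solutions are $u'-\rmi hTu$ and $\rmi u$, so $E_\mathrm{e}=E_\mathrm{o}=0$.

Letting $x\to\infty$ in \eqref{e:border}, we see that the matrix \eqref{e:matrix} maps $(P,Q)(\infty)$ to $(0,\tau)$. Its upper left entry is close to $-4$. If $\Delta(\lambda,\nu)=0$, the second row is a multiple of the first, so $\tau=0$. If also $\Re\nu<\eta$, then $w^\mathrm{e},w^\mathrm{o}$ form a basis of admissible solutions, and the factors in \eqref{e:evans} are $\iota E_\mathrm{e}$ and $\iota E_\mathrm{o}$. For arbitrary $\nu$, the same relation gives $P(\infty)=\rmO_2\,Q(\infty)$ and $\tau=\rmO_3\,Q(\infty)$.

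It remains to compute the expansions. We write $w^\mathrm{e}=(p_*,q_*)+\sum_{j\geq2}(p_j,q_j)$, where $(p_*,q_*)$ is the solution for $\lambda=\nu=0$ and $(p_j,q_j)$ collects the remaining terms of order $j$. These terms are polynomially bounded, with $p_j(0)=q_j'(0)=0$. By \eqref{e:profile} and \eqref{e:a},
\begin{gather*}
p_*=S+\rmO_2,\qquad q_*=-hT^2+\tfrac1{10}\mu_1(3S^2-2S)+\rmO_3,\\
\Gamma\begin{pmatrix}p_*\\q_*\end{pmatrix}=\begin{pmatrix}h(\frac32S-T^2)+(\delta-\frac25\mu_1)S+\frac3{10}\mu_1S^2+\rmO_3\\-S+\rmO_2\end{pmatrix}.
\end{gather*}
In particular, $Q(\infty)=\rmO_1$ and $\tau=\rmO_4$. We now insert \eqref{e:L} into \eqref{e:border} and compare orders, using that each Taylor coefficient of $Q=(1-\nu\log\cosh x+\ldots)q$ is bounded.

At order two, $L_1p_2=0$ and $L_2q_2=-\lambda S$, and $q_2$ is bounded. Hence $p_2=0$ and $q_2=-\lambda/2$.

At order three,
\[
L_1p_3=2hSq_2+h\lambda(\tfrac32S-T^2)=h\lambda(\tfrac12S-T^2),\qquad L_2q_3=0.
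\]
Since $\int_0^\infty S^2\rmd x=\frac23$ and $\int_0^\infty ST^2\rmd x=\frac13$, (F1) gives $p_3'(0)=0$. The function $q_3+h\nu T^2\log\cosh x$ is bounded, so $q_3=-h\nu(xT-1)$ and $Tq_3'-Sq_3=-h\nu$.

At order four,
\begin{align*}
L_1p_4&=-2h(Tq_3'-Sq_3)+(\lambda+\tfrac35\mu_1S^2)q_2+\lambda\big[(\delta-\tfrac25\mu_1)S+\tfrac3{10}\mu_1S^2\big]\\
&=2h^2\nu-\tfrac12\lambda^2+(\delta-\tfrac25\mu_1)\lambda S.
\end{align*}
Applying (F1) with $\int_0^\infty S\rmd x=1$ gives the expansion of $E_\mathrm{e}$.

For $w^\mathrm{o}$, we have $(p_*,q_*)=(0,T)+\rmO_2$ and $\tau=\rmO_3$. At order two, $L_2q_2=0$, $q_2'(0)=0$, and $q_2-\nu T\log\cosh x$ is bounded. Thus $q_2=\nu(xT-1)$, and $E_\mathrm{o}=-\nu+\rmO_3$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of the main theorem}\label{s:nl}

We fix $(b,c)$ such that (S1) and (S2) hold with $n=3$, together with an $\eta\in(0,1)$ as in (S2). Constants denoted by $C$ depend only on these choices. Let $X=X_\eta$ and $X^1=\{w:w,w'\in X\}$, and let $\mathcal{P}$ be the spectral projection of $\cL$ onto the span of $e_1,e_2,e_3$. Since $\cL$ is sectorial, (S2) implies \cite[\S1.5]{Henry81} that there is an $\eta_0>0$ with
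\begin{equation}\label{e:semi}
\|\rme^{t\cL}(1-\mathcal{P})\|_{X^1\to X^1}+t^{1/2}\|\rme^{t\cL}(1-\mathcal{P})\|_{X\to X^1}\leq C\rme^{-2\eta_0t}.
\end{equation}

\subsection{Derivation of a modulated formulation}

We first record a short-time estimate.

\begin{Lemma}\label{l:short}
If $\dist_0(A_0,H_0)$ is small, then the solution exists for $0\leq t\leq1$ and satisfies
\[
\dist_j(A(t),H_0)\leq C\dist_j(A_0,H_0)\quad(j=0,4),\qquad\dist_4(A(1),H_0)\leq C\dist_0(A_0,H_0),
\]
where for $j=4$ the right-hand side of the first inequality is assumed to be small.
\end{Lemma}

\begin{proof}
The supremum of $|H_0|$ over an interval of length one is bounded below. The optimal phases $\vartheta(y)$ in the definition of $\dist_j$ therefore differ by at most $C\dist_j$ between neighbouring intervals. Hence $A_0-\rme^{\rmi\vartheta(y)}H_0$ and its first $j$ derivatives are bounded by $C\dist_j(A_0,H_0)(1+|x-y|)$, and for $y=0$ we may use $\vartheta=0$. As long as $A$ is bounded, $A-\rme^{\rmi\vartheta(y)}H_0$ solves a linear parabolic system with bounded coefficients. The usual Duhamel and smoothing estimates with the weight $(1+|x-y|)^{-1}$ hold uniformly in $y$ and give the stated bounds. The bound for $j=0$ in turn keeps $A$ bounded on $[0,1]$.
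\end{proof}

It thus suffices to prove Theorem~\ref{t:main} with $\epsilon$ replaced by $\dist_4(A_0,H_0)$, and we do so from now on.

We need coordinates that are Cartesian near the core, where $H_0$ vanishes, and logarithmic in the far field. Write $H_s=\rme^{\rmi\Theta_s}u_s$ with $u_s=\kappa_s(\tanh(\kappa_sx)+(\alpha+2\rmi)s)$. Choose a smooth cut-off $\zeta$ that vanishes for $|x|\leq1$ and equals one for $|x|\geq2$, and set
\[
\Psi_s(w)=\rme^{\rmi\Theta_s}\left(u_s+\frac{\rme^{\chi_sw}-1}{\chi_s}\right),\qquad\chi_s=\frac\zeta{u_s},
\]
where the quotient equals $w$ when $\chi_s=0$. For $|x|\geq2$, we have $\Psi_s(w)=H_s\rme^z$ with $z:=w/u_s$. Define
\[
\sn{z}_j:=\|\Re z\|_{L^\infty}+\|z_x\|_{C^{j-1}}.
\]
If $s$ and $\dist_4(B,H_s)$ are small, then taking a continuous logarithm gives a unique $w$ that is small near the core and satisfies $B=\Psi_s(w)$. Moreover,
\begin{align}
\|w\|_{C^4[-3,3]}+\sn{z}_{4,\,|x|\geq2}&\leq C\dist_4(B,H_s),\label{e:eq1}\\
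\dist_0(B,H_s)&\leq C\big(\|w\|_{C^0[-3,3]}+\sn{z}_{1,\,|x|\geq3}\big).\label{e:eq2}
\end{align}
In particular, $w$ and its first four derivatives are bounded by $C\dist_4(B,H_s)(1+|x|)$.

Suppose that $\dist_4(B,H_0)$ is small, and consider the map
\[
(\vartheta,y,s)\longmapsto w=\Psi_s^{-1}\big(\rme^{-\rmi\vartheta}B(\cdot+y)\big)\in X.
\]
It is $C^1$, and its partial derivatives differ from $-e_1$, $e_2$, $-e_3$ by $\rmO(\dist_4(B,H_0)+|\vartheta|+|y|+|s|)$. There are therefore unique small parameters for which $\mathcal{P}w=0$, and these parameters and $\|w\|_{X^1}$ are bounded by $C\dist_4(B,H_0)$. Applying this along the solution, we obtain $C^1$ functions $\vartheta(t),y(t),s(t)$ such that
\begin{equation}\label{e:ansatz}
B(\xi,t):=\rme^{-\rmi\vartheta(t)}A(\xi+y(t),t)=\Psi_{s(t)}(w(\xi,t)),\qquad\mathcal{P}w(t)=0.
\end{equation}
This decomposition can be continued as long as
\[
\mathcal{H}(t):=\sup_{0\leq t'\leq t}\dist_4(B(t'),H_0)
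\]
remains small, and then $|s(t)|\leq C\mathcal{H}(t)$. By Lemma~\ref{l:short}, $\mathcal{H}(1)\leq C\epsilon$, and $\mathcal{H}$ is continuous for $t\geq1$ by parabolic regularity. Let
\[
\pi=(\pi_1,\pi_2,\pi_3):=(\dot\vartheta+\Omega_s,\;\dot y-V_s,\;\dot s).
\]

\begin{Proposition}\label{p:boot}
There are $K,\epsilon_0>0$, where $K$ can be taken arbitrarily large, such that the following holds for $\epsilon\leq\epsilon_0$ and $\delta:=K\epsilon$. If $t_1\geq1$ and $\mathcal{H}(t_1)\leq\delta$, then $\mathcal{H}(t_1)\leq\delta/2$, and
\begin{equation}\label{e:decay}
\|w(t)\|_{X^1}\leq C\epsilon\rme^{-\eta_0t},\qquad|\pi(t)|\leq C\delta\epsilon\rme^{-\eta_0t}\qquad(0\leq t\leq t_1).
\end{equation}
\end{Proposition}

Theorem~\ref{t:main} follows from this proposition. Indeed, by continuity, the solution is global, $\mathcal{H}\leq K\epsilon$, and \eqref{e:decay} holds for all $t$. Consequently $s(t)$, $y(t)-V_{s_\infty}t$ and $\vartheta(t)+\Omega_{s_\infty}t$ converge at the rate $\epsilon\rme^{-\eta_0t}$ to limits $s_\infty,y_\infty,\vartheta_\infty=\rmO(\epsilon)$. The bound on $\mathcal{H}$ gives the first estimate of the theorem. The second follows from
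\[
|\Psi_s(w)-H_s|\leq C|w|\leq C\rme^{\eta|\xi|}\|w\|_{X^1},\qquad|\partial_sH_s|\leq C(1+|\xi|).
\]
Finally, \eqref{e:decay} gives $s_\infty=s(0)+\rmO(\epsilon^2)$. For $A_0=H_0+\sigma v$, we have $s(0)=\sigma\ell(v)+\rmO(\sigma^2)$, where $\ell(v)$ is the coefficient of $e_3$ in $\mathcal{P}(v\cosh^{-\rmi\alpha}x)$. This functional is nonzero because $C_c^\infty$ is dense in $X$.

The rest of the paper proves the proposition. We assume that $\mathcal{H}(t_1)\leq\delta$ with $\delta$ small, and the constants $C$ will not depend on $K$ or $t_1$.

\subsection{Estimates near the core}

The function $B$ solves \eqref{e:main} with the additional terms $\dot yB_\xi-\rmi\dot\vartheta B$. For $|\xi|\geq2$, this gives
\begin{equation}\label{e:z}
z_t=\gamma\left(z_{\xi\xi}+z_\xi^2+2\frac{H_s'}{H_s}z_\xi-\beta|H_s|^2(\rme^{2\Re z}-1)\right)+\dot yz_\xi-\rmi\pi_1+\pi_2\frac{H_s'}{H_s}-\pi_3\frac{\partial_sH_s}{H_s}.
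\end{equation}
On the whole line, we substitute \eqref{e:ansatz} and divide by the nonzero complex number $\partial_w\Psi_s$. As $\Psi_s$ is holomorphic in $w$, the only term with second derivatives is $\gamma w_{\xi\xi}$, and we obtain
\begin{equation}\label{e:w}
w_t=\cL w-\pi_1e_1+\pi_2e_2-\pi_3e_3+\mathcal{N},\qquad|\mathcal{N}|\leq C\delta\big(|w|+|w_\xi|+(1+|\xi|)|\pi|\big).
\end{equation}
For $|\xi|\leq2$, the bound on $\mathcal{N}$ is Taylor's theorem in $(s,w,w_\xi)$. For $|\xi|\geq2$, it follows from \eqref{e:z}. Indeed, the coefficients $u_s$, $H_s'/H_s$, $|H_s|^2$ and their $\xi$-derivatives differ from their values at $s=0$ by $\rmO(|s|)$ uniformly in $\xi$. The nonlinear terms are quadratic in $(\Re z,z_\xi)$, which is bounded both by $C\delta$ and by $C(|w|+|w_\xi|)$.

Applying $\mathcal{P}$ to \eqref{e:w} yields $|\pi|\leq C\delta(\|w\|_{X^1}+|\pi|)$, so that $|\pi|+\|\mathcal{N}\|_X\leq C\delta\|w\|_{X^1}$. Applying $1-\mathcal{P}$ and using \eqref{e:semi}, we find
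\[
\|w(t)\|_{X^1}\leq C\epsilon\rme^{-2\eta_0t}+C\delta\int_0^t(t-t')^{-1/2}\rme^{-2\eta_0(t-t')}\|w(t')\|_{X^1}\rmd t'.
\]
For small $\delta$, this implies \eqref{e:decay}. In particular, $|s(t)|\leq C\epsilon$. Interpolating on unit intervals between $|w|\leq C\epsilon\rme^{\eta|\xi|-\eta_0t}$ and the $C^4$ bound that follows from \eqref{e:eq1}, we also obtain
\begin{equation}\label{e:interp}
\sum_{j\leq3}\rme^{-|\xi|}|\partial_\xi^jw(\xi,t)|\leq C\epsilon^{1/4}\delta^{3/4}\rme^{-\eta_0t/4}.
\end{equation}

\subsection{Estimates in the far field}

If $\rme^{\rmi\alpha x+Z}$ solves \eqref{e:main}, then $Z$ satisfies
\begin{equation}\label{e:Z}
Z_t=\gamma\left(Z_{xx}+Z_x^2+2\rmi\alpha Z_x-\beta(\rme^{2\Re Z}-1)\right)+g,\qquad x\in\R,
\end{equation}
with $g=0$. The following lemma, proved in \S\ref{s:far}, controls amplitude and wave number on arbitrarily long time intervals. It makes no assumption on the size of the phase $\Im Z$.

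\begin{Lemma}\label{l:far}
Assume (S1). For each $\theta_1>0$ there are $\theta,\delta_0>0$ such that the following holds for all $t_1\geq0$ and $\delta\leq\delta_0$. If $Z$ solves \eqref{e:Z} with
\[
\sn{Z(t)}_4\leq\delta,\qquad\sn{Z(0)}_4\leq\theta\delta,\qquad\sn{g(t)}_2\leq\theta\delta\rme^{-\eta_0t/4}\qquad(0\leq t\leq t_1),
\]
then $\sn{Z(t_1)}_1\leq\theta_1\delta$.
\end{Lemma}

As $\xi\to\infty$, the functions $|H_s|$ and $H_s'/H_s$ converge to constants $\varrho_s=1+\rmO(s)$ and $\rmi k_s=\rmi\alpha+\rmO(s)$. The errors and their derivatives are $\rmO(\rme^{-\xi})$. Passing to the limit in the profile equation shows that $\gamma(\alpha^2-k_s^2-\beta(\varrho_s^2-1))$ is imaginary. Let $\zeta_+$ be a smooth cut-off that vanishes for $\xi\leq2$ and equals one for $\xi\geq3$, and define
\[
Z(x,t)=\zeta_+(\xi)z(\xi,t)+\log\varrho_{s(t)}+\rmi(k_{s(t)}-\alpha)\xi,\qquad\xi=x-y(t).
\]
By \eqref{e:eq1}, we have $\sn{Z(t)}_4\leq C\delta$ and $\sn{Z(0)}_4\leq C\epsilon$. By \eqref{e:z}, $Z$ solves \eqref{e:Z} with a forcing $g$ made up of three kinds of terms:
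\begin{itemize}
\item imaginary terms that are independent of $x$, which do not contribute to $\sn{g}_2$;
\item products of $\pi_j$ with functions that are bounded in $\sn{\cdot}_2$;
\item terms in $(z,z_\xi)$ that vanish at zero and either are supported in $[2,3]$ or carry a factor $H_s'/H_s-\rmi k_s$ or $|H_s|^2-\varrho_s^2$.
\end{itemize}
Estimates \eqref{e:decay} and \eqref{e:interp} therefore give $\sn{g(t)}_2\leq CK^{-1/4}\delta\rme^{-\eta_0t/4}$.

Given $\theta_1>0$, we can thus apply Lemma~\ref{l:far}, with $C\delta$ in place of $\delta$, if $K$ is large and $\delta$ is small. It yields $\sn{z(t)}_{1,\,\xi\geq3}\leq C(\theta_1\delta+\epsilon)$. Reflection in $x$ gives the same bound for $\xi\leq-3$. Together with \eqref{e:eq2} and \eqref{e:decay}, we obtain
\[
\dist_0(B(t),H_0)\leq C(\theta_1\delta+\epsilon)\qquad(0\leq t\leq t_1).
\]
For $t\geq1$, we apply Lemma~\ref{l:short} to the solution that starts at $B(t-1)$. Since $V_0=\Omega_0=0$, the parameters $y$ and $\vartheta$ change by at most $C\epsilon$ on $[t-1,t]$. Hence $\mathcal{H}(t_1)\leq C(\theta_1+K^{-1})\delta$. Choosing first $\theta_1$, then $K$ and finally $\epsilon_0$ completes the proof of Proposition~\ref{p:boot}.

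\subsection{Proof of Lemma~\ref{l:far}}\label{s:far}

The proof uses a long time $\tau$ and a small inverse length $\sigma$. We choose $\tau$ first, then $\sigma$, and then $\theta$ and $\delta_0$. The constants $C$ are independent of these four numbers and of $t_1$, while $C_\tau$ may depend on $\tau$.

\paragraph{Step 1: an equation for the wave number.}
Write $Z=(1+\rmi c)\rho+\rmi\phi$ with $\rho,\phi$ real, and set $m=\phi_x$ and $Y=Z_{xx}$. Let $\mathcal{F}=\gamma(Z_{xx}+Z_x^2+2\rmi\alpha Z_x)$ and $\tilde g=\Im g-c\Re g$. Since $\gamma\beta=\beta_*(1+\rmi c)$, equation \eqref{e:Z} becomes
\begin{equation}\label{e:rhophi}
\rho_t=-\beta_*(\rme^{2\rho}-1)+\Re\mathcal{F}+\Re g,\qquad\phi_t=\Im\mathcal{F}-c\Re\mathcal{F}+\tilde g.
\end{equation}
Define $R(m)$ by $\beta_*(\rme^{2R}-1)=-(m^2+2\alpha m)$, and let
\[
r=\rho-R(m),\qquad\cG=|r|+|\rho_x|+|Y|+|Y_x|\leq C\delta.
\]
The quantity $\cG$ vanishes on all nearby plane waves. The second equation in \eqref{e:rhophi} has the form
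\[
\phi_t=-\omega(m)+a_1m_x+a_2\rho_{xx}+a_3(m)\rho_x+a_4\rho_x^2+\tilde g,
\]
where $\omega(m)=(b-c)(m^2+2\alpha m)$, the function $a_3$ is affine, and $a_1,a_2,a_4$ are constants. We differentiate and use the identity $a_3\rho_x=a_3R'm_x+(a_3r)_x-a_3'm_xr$ to get
\begin{equation}\label{e:m}
m_t+a(m)m_x-D(m)m_{xx}=G_{xx}+Q+\tilde g_x,\qquad|G|\leq C\cG,\quad|Q|\leq C\cG^2.
\end{equation}
Here $a=\omega'$, $D=a_1+a_3R'$ and $G=a_2\rho_x+a_3r$. On the critical Fourier mode of the linearized equation, we have $r=\rmO(\xi)m$, so that $G_{xx}=\rmO(\xi^3)m$. Therefore $D(0)=D_0$, and $D(m)\geq D_0/2$ for small $\delta$.

From \eqref{e:Z} and \eqref{e:rhophi}, we also obtain
\begin{align}
(\rho_x)_t&=-(2\beta_*+\rmO(\delta))\rho_x+\rmO(|Y|+|Y_x|+\sn{g}_1),\label{e:d1}\\
r_t&=-(2\beta_*+\rmO(\delta))r+\rmO(|\rho_x|+|Y|+|Y_x|+\sn{g}_1),\label{e:d2}\\
Y_t&=\cL_\infty Y+\rmO(\delta\cG)+g_{xx}.\label{e:d3}
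\end{align}

\paragraph{Step 2: the weight.}
Let $J_\sigma(x)=\frac\sigma\pi\sech(\sigma x)$. This function has integral one and satisfies $|J_\sigma'|\leq\sigma J_\sigma$ and $|J_\sigma''|\leq\sigma^2J_\sigma$. Put $\bar a=J_\sigma*a(m)$ and $\bar D=J_\sigma*D(m)$. We fix $x_0\in\R$, solve
\[
-v_t=(\bar av)_x+(\bar Dv)_{xx},\qquad v(x,t_1)=J_\sigma(x-x_0)
\]
backwards in time, and define $W=J_\sigma*v$. The quotient $v/J_\sigma(\cdot-x_0)$ solves a scalar parabolic equation with bounded coefficients that are smooth in $x$. On $[0,t_1]$, it is thus bounded above and away from zero and has bounded derivatives, which justifies the integrations by parts below. Both $v$ and $W$ are probability densities, and
\begin{equation}\label{e:slow}
|W_x|+|W_t|\leq C\sigma W.
\end{equation}
We write $\wn{f}^2=\int_0^{t_1}\!\int_\R W|f|^2\rmd x\rmd t$ and claim that
\begin{equation}\label{e:fisher}
\int_0^{t_1}\!\int_\R\frac{W_{xx}^2}W\rmd x\rmd t\leq C\big(\sigma^2+\wn{m_x}^2\big).
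\end{equation}
To see this, let $\psi=v_x/v$ and $I(t)=\int v\psi^2\rmd x$, so that $I(t_1)\leq\sigma^2$. Using $-v_t=(v(\bar D\psi+\bar a+\bar D_x))_x$ and $v(2\psi_x+\psi^2)_x=2(v\psi_x)_x$, we compute
\[
\dot I=-\int(2\psi_x+\psi^2)v_t\rmd x=2\int v\psi_x\big(\bar D\psi_x+\bar D_x\psi+\bar a_x+\bar D_{xx}\big)\rmd x.
\]
The identity $\int v\psi^4=-3\int v\psi^2\psi_x$ gives $\int v\psi^4\leq9\int v\psi_x^2$. Young's inequality and $I(0)\geq0$ then imply
\[
\iint v\psi_x^2\leq C\sigma^2+C\iint v\big(\bar a_x^2+\bar D_{xx}^2+\bar D_x^4\big)\leq C\sigma^2+C\iint v\,(J_\sigma*m_x^2)=C\big(\sigma^2+\wn{m_x}^2\big).
\]
Since $v_{xx}=v(\psi_x+\psi^2)$ and $W_{xx}^2/W\leq J_\sigma*(v_{xx}^2/v)$, the claim follows.

\paragraph{Step 3: $m_x$ controls $\cG$.}
We multiply \eqref{e:d1} by $W\rho_x$ and \eqref{e:d2} by $Wr$ and integrate. For small $\sigma$ and $\delta$, \eqref{e:slow} gives
\begin{equation}\label{e:damped}
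\int_\R W(r^2+\rho_x^2)\big|_{t=t_1}\rmd x+\wn{r}^2+\wn{\rho_x}^2\leq C\big(\wn{Y}^2+\wn{Y_x}^2+\theta^2\delta^2\big).
\end{equation}

Next, let $\mathcal{M}(\xi)$ be the matrix symbol of $\cL_\infty$. By (S1) and parabolicity, $|\rme^{t\mathcal{M}(\xi)}|\leq C\rme^{-t\xi^2/C}$. The kernel of $\mathcal{M}(0)$ is spanned by $(0,1)$, so the first row of the critical spectral projection is $\rmO(\xi)$. Hence the convolution operator
\[
f\longmapsto\big(\Re\rme^{\tau\cL_\infty}f,\;\partial_x\rme^{\tau\cL_\infty}f\big)
\]
has norm at most $C\tau^{-1/2}$ on $L^2(\R)$. Its kernel has Gaussian decay, and $|\sqrt{W(x)/W(x')}-1|\leq\sigma|x-x'|\rme^{|x-x'|}$. Its norm on $L^2(W\rmd x)$ is therefore at most $C\tau^{-1/2}+C_\tau\sigma$. For $0<t\leq\tau$, the Gaussian bounds also show that $\rme^{t\cL_\infty}$ and $\partial_x\rme^{t\cL_\infty}$ have norm at most $C_\tau t^{-1/2}$ on $L^2(W\rmd x)$. If $\sigma\tau$ is small, $W$ changes by at most a factor of two over a time interval of length $\tau$.

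We apply Duhamel's formula to \eqref{e:d3} on $[t-\tau,t]$ when $t\geq\tau$. When $t<\tau$, we apply it on $[0,t]$ and use that $Y$ and $Y_x$ are $\rmO(\theta\delta)$ initially. Young's inequality in time then gives
\begin{equation}\label{e:high}
\wn{\Re Y}+\wn{Y_x}\leq\big(C\tau^{-1/2}+C_\tau(\sigma+\delta)\big)\wn{\cG}+C_\tau\theta\delta.
\end{equation}
Now $\Im Y=m_x+c\Re Y$. Combining \eqref{e:damped} and \eqref{e:high}, with $\tau$ large and then $\sigma,\delta$ small, we obtain
\begin{equation}\label{e:G}
\wn{\cG}\leq C\wn{m_x}+C_\tau\theta\delta.
\end{equation}

\paragraph{Step 4: the energy estimate.}
Let $F=m^2/2$. The equation for $v$ gives
\[
\frac{\mathrm{d}}{\mathrm{d}t}\int WF\rmd x=\int W(F_t+aF_x-DF_{xx})\rmd x+\mathcal{R},
\]
where $a$ and $D$ are evaluated at $m(x,t)$ and
\[
\mathcal{R}=\iint v(x')J_\sigma(x'-x)\Big[\big(\bar a(x')-a(x)\big)F_x(x)-\big(\bar D(x')-D(x)\big)F_{xx}(x)\Big]\rmd x\rmd x'.
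\]
The probability measure $J_\sigma(x'-x)\rmd x$ is comparable to a two-sided exponential distribution, so it satisfies the Poincar\'e inequality with constant $C\sigma^{-2}$. The numbers $\bar a(x')$ and $\bar D(x')$ are the means of $a$ and $D$ with respect to this measure. Since $|F_x|+|F_{xx}|\leq C\delta\cG$, we conclude that $|\mathcal{R}|\leq C\sigma^{-1}\delta\int W\cG^2\rmd x$.

By \eqref{e:m},
\[
F_t+aF_x-DF_{xx}=-Dm_x^2+mG_{xx}+mQ+m\tilde g_x.
\]
In the term with $G$, we integrate by parts twice. Using \eqref{e:slow}, \eqref{e:fisher} and $|m_{xx}|\leq C|Y_x|$, we find
\begin{align*}
\left|\iint WmG_{xx}\right|&=\left|\iint(W_{xx}m+2W_xm_x+Wm_{xx})G\right|\\
&\leq C\delta(\sigma+\wn{\cG})\wn{\cG}+C\sigma\wn{\cG}^2+C\wn{Y_x}\wn{\cG}.
\end{align*}
The term $mQ$ contributes at most $C\delta\wn{\cG}^2$. The initial data and $m\tilde g_x$ contribute at most $C\theta\delta^2$. Inserting \eqref{e:high}, we arrive at
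\[
\int Wm^2\big|_{t=t_1}\rmd x+D_0\wn{m_x}^2\leq\left(C\tau^{-1/2}+C_\tau\Big(\sigma+\frac\delta\sigma\Big)\right)\wn{\cG}^2+C_\tau(\sigma+\theta)\delta\wn{\cG}+C\theta\delta^2.
\]
We now fix $\tau$ large. For small $\sigma$ and $\delta/\sigma$, \eqref{e:G} and Young's inequality allow us to absorb the terms with $\wn{\cG}$. Adding \eqref{e:damped}, we obtain
\[
\int_\R W(m^2+r^2+\rho_x^2)\big|_{t=t_1}\rmd x\leq C_\tau(\sigma^2+\theta)\delta^2.
\]

Finally, $W(x,t_1)\geq\sigma/C$ for $|x-x_0|\leq1$. The function $f=(m,r,\rho_x)(\cdot,t_1)$ and its derivative are bounded by $C\delta$, so that
\[
|f(x_0)|^3\leq C\delta\int_{x_0-1}^{x_0+1}|f|^2\rmd x\leq C_\tau\Big(\sigma+\frac\theta\sigma\Big)\delta^3.
\]
As $x_0$ was arbitrary and $|\rho|+|Z_x|\leq C|f|$, we get $\sn{Z(t_1)}_1\leq\theta_1\delta$ by choosing first $\sigma$ and then $\theta$ and $\delta_0$ small. This proves Lemma~\ref{l:far}, and with it Theorem~\ref{t:main}.\qed

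%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
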